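\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{Main}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Lemma]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\col}{col}

\title{The corrected Durfee conjecture for surfaces and threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Kerner and N\'emethi disproved Durfee's bound for the singularity genus $p_g$ of an isolated complete intersection singularity in terms of its Milnor number $\mu$, and conjectured a corrected bound. We prove their conjecture for all surface and threefold singularities, in every codimension $r$. In every dimension $n\ge2$ we prove $\mu>2^np_g$, where $2^n$ is the best constant independent of $r$. For $n\ge4$ we obtain the conjectured bound up to an explicit factor, which is at least $1/2$ and tends to $1$ as $r\to\infty$.
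\end{abstract}
\maketitle

\section{Introduction}
Throughout, $(X,0)\subset(\C^N,0)$ is an isolated complete intersection singularity (ICIS) of dimension $n\ge2$ and codimension $r=N-n$. We compare its Milnor number $\mu$ with its singularity (geometric) genus $p_g$.

Durfee \cite{Du} conjectured that $\mu\ge6p_g$ for $n=2$. Kerner and N\'emethi \cite{KN1} showed that this fails for every $r\ge2$. For cones over smooth complete intersections of multidegree $(d,\dots,d)$ the ratio $\mu/p_g$ tends, as $d\to\infty$, to
\begin{equation}\label{eq:C}
C_{n,r}=\binom{N-1}{n}\Big/\sum_{k_1+\dots+k_r=n}\ \prod_{i=1}^r\frac1{(k_i+1)!}.
\end{equation}
These numbers decrease with $r$, from $C_{n,1}=(n+1)!$ to the limit $2^n$. This led to the following correction.

\smallskip
{\bf Conjecture} \cite{KN1}. {\em One has

$\bullet$ $\mu\ge6p_g$ if $n=2$ and $r=1$,

$\bullet$ $\mu>4p_g$ if $n=2$,

$\bullet$ $\mu\ge C_{n,r}\,p_g$ if $n\ge3$.}
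\smallskip

The closest earlier results are these:
\smallskip

\cite{KN1} treats homogeneous germs, proving the case $n=3$ and the bound $\mu\ge2^np_g$;

\cite{KN2} proves the conjecture for homogeneous germs of any dimension $n\ge3$;

\cite{KN3} treats Newton non-degenerate germs with sufficiently large diagrams;

\cite{En} proves $C_{2,r}p_g\le\mu+1-\chi_{top}(E_{min})$ for all surfaces, where $E_{min}$ is the exceptional curve of the minimal resolution (its Euler number can be very negative);

\cite{LYZ} proves the hypersurface case $r=1$, $n\ge3$, in a refined form. Its introduction also describes the proofs for $r=1$, $n=2$, and an argument of Du for $r=1$, $n\ge3$.
\smallskip

We impose no condition on the germ. Since $C_{n,r}$ decreases with $r$, we may and do assume that $N$ is the embedding dimension.

\begin{Main}
Let $(X,0)$ be a singular ICIS of dimension $n\ge2$, codimension $r$ and multiplicity $\nu$.
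\begin{enumerate}
\item If $n=2$, then $\mu\ge4p_g+\nu-1$.
\item If $n=3$, then $\mu>C_{3,r}\,p_g=8\,\frac{r+2}{r}\,p_g$.
\item For every $n$ one has $\mu>2^np_g$.
\item For every $n$ one has $\mu\ge\rho_{n,r}\,C_{n,r}\,p_g$, where
$\rho_{n,r}=\dfrac{(r-1)(N-2)+\binom n2}{(N-1)(N-2)}\ge\dfrac12$.
\end{enumerate}
\end{Main}

Thus the Conjecture holds for $n\le3$. Equality holds in (1) for cones over smooth complete intersections of quadrics. By the examples of \cite{KN1}, the constant in (2) is optimal for each $r$, and the constant in (3) is optimal for each $n$. For $n\ge4$ and $r\ge2$ we do not prove the Conjecture: part (4) misses it by the factor $\rho_{n,r}$.

In \S\ref{s:conv} we prove two convexity inequalities for the Jacobian module, using ideals of leading coefficients as in the theory of Okounkov bodies \cite{LM}. In \S\ref{s:all} they are combined with reduction to characteristic $p$. The Cartier operator was applied to Durfee-type bounds for hypersurfaces in \cite{LYZ}, and Frobenius methods in the work of Du cited there. Surfaces are treated in \S\ref{s:2}. In \S\ref{s:3} we fibre a threefold by curves, as \cite{En} does for surfaces, and bound $p_g$ by a local form of Mumford's Riemann--Roch computation for the Hodge bundle \cite{Mu}.

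\section{Background}\label{s:back}
Let $X=\{f_1=\dots=f_r=0\}$, where each $f_i$ has order at least two. By finite determinacy and Bertini's theorem we may assume that $X$ is the affine part of a complete intersection $\overline X\subset\PP^N$ of multidegree $(d,\dots,d)$, smooth outside $0$ and transversal to the hyperplane at infinity. Here $d$ can be as large as we wish. We write $(\cO,\fm)$ for the local ring at $0$, and $\col$ for the colength of an ideal or a submodule.

\subsection{The Milnor numbers of sections}
Let $\mu^{(k)}$ be the Milnor number of a general $k$-dimensional linear section of $X$ through $0$. Thus $\mu^{(n)}=\mu$ and $\mu^{(0)}=\nu-1$. Put
\[
e_0=\nu,\qquad e_k=\mu^{(k)}+\mu^{(k-1)}\quad(1\le k\le n),\qquad v_k=e_k\Big/\binom{k+r-1}{k}.
\]
If the curve section has $b$ branches and delta invariant $\delta$, then $2\delta=\mu^{(1)}+b-1$. Hence
\begin{equation}\label{eq:e1}
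e_1=2\delta+\nu-b\ge2\delta .
\end{equation}

\subsection{The singularity genus}
Let $\pi:Y\to X$ be a resolution which is an isomorphism outside $0$, whose reduced exceptional divisor $E$ has normal crossings. We require that $\fm$ and the ideal of maximal minors of $(\partial_jf_i)$ become invertible on $Y$, equal to $\cO_Y(-H)$ and $\cO_Y(-J)$ respectively. Then $J\ge rH$. The sheaf $\omega_X$ is generated by $\Omega=dx_1\cdots dx_N/df_1\cdots df_r$. Write $\omega_Y=\cO_Y(-Z)\,\Omega$.

Let $p_g'$ be the genus of a general hyperplane section $X'=\{z=0\}$. Inside $\omega_X$ we have
\begin{equation}\label{eq:pg}
\col\pi_*\omega_Y=p_g,\qquad \col\pi_*\omega_Y(-H)=p_g+p_g'.
\end{equation}
The first equality is the usual dual description of $p_g$. For the second, divide by $z$ and compare the adjunction sequences of $X'$ and of its strict transform, using $R^1\pi_*\omega_Y=0$.

The forms $dx_j$ generate a locally free subsheaf $\cQ\subset\Omega^1_Y$ of rank $n$, the dual Nash bundle, with $\det\cQ=\cO_Y(-J)\,\Omega$. For general $z$ the section $dz$ of $\cQ$ has no zero on $E$, and this remains true on any higher resolution. Let $H_z\ge H$ be the exceptional part of the divisor of $z$. At the generic point of a component of $E$, the sheaf $\det\cQ$ is generated by some $dz\wedge dx_{j_2}\wedge\dots\wedge dx_{j_n}$. This is $z\,x_{j_2}\cdots x_{j_n}$ times a form with at most a simple pole. Therefore
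\begin{equation}\label{eq:log}
Z-E+H_z\le J-(n-1)H .
\end{equation}

For $n=2$ let $K$ be the canonical cycle of the minimal resolution. We use Laufer's formula \cite{La,Lo} and Enokizono's theorem \cite[Theorem 0.1]{En}, the latter rewritten by means of the former:
\begin{equation}\label{eq:LE}
\mu+1=12p_g+K^2+\chi_{top}(E_{min}),\qquad -K^2\le\frac{24r}{3r+1}\,p_g .
\end{equation}

\subsection{The Jacobian module}
Let $M\subset\cO[\eta_1,\dots,\eta_r]_1$ be the module generated by the linear forms $\sum_i\partial_jf_i\,\eta_i$, $1\le j\le N$. Its powers $M^k\subset\cO[\eta]_k$ have finite colength. By the L\^e--Greuel formula its Buchsbaum--Rim multiplicity is $e_n$. For $k<n$ the polar multiplicity $(-1)^{n-k-1}c_k(\cQ)H^{n-k}$ equals $e_k$; see \cite{LT,Ga}.

Introduce a symbol $L$. For divisors $G_i$ supported on $E$ set
\[
\br{L^n}=v_n,\qquad
\br{L^kG_1\cdots G_{n-k}}=\frac{(-1)^{n-k-1}}{\binom{k+r-1}{k}}\;c_k(\cQ)\,G_1\cdots G_{n-k}\quad(0\le k<n),
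\]
and extend linearly. Then
\begin{equation}\label{eq:rules}
\br{L^kH^{n-k}}=v_k,\qquad \br{rL\,G_1\cdots G_{n-1}}=\br{J\,G_1\cdots G_{n-1}} .
\end{equation}
In particular $e_1=\br{JH^{n-1}}\ge r\nu$, that is, $v_1\ge v_0$.

Let $\fg_1,\dots,\fg_l$ be $\fm$-primary ideals with $\fg_i\cO_Y=\cO_Y(-G_i)$. Write $\fg^t=\prod\fg_i^{t_i}$ and $G_t=\sum t_iG_i$. As $(k,t)\to\infty$ along a ray,
\begin{equation}\label{eq:BR}
\col(\fg^tM^k)\sim\frac{k^{r-1}}{(r-1)!\,n!}\,\br{(kL+G_t)^n}.
\end{equation}
This is the intersection formula for mixed Buchsbaum--Rim multiplicities \cite{KT}. To check the normalization, let $\zeta$ be the tautological class on the projective bundle of the locally free sheaf $M\cO_Y$. Then $\zeta^{r-1+i}$ pushes forward to $c_i(\cQ)$, and the length of $M^k/\fg^tM^k$ is asymptotic to $\big((k\zeta)^{N-1}-(k\zeta-G_t)^{N-1}\big)/(N-1)!$.

\section{The convexity inequalities}\label{s:conv}
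Fix $\fg_1,\dots,\fg_l$ as above ($l=0$ is allowed), and order the monomials in $\eta$ lexicographically. For $u=(\alpha,t)\in\mathbb N^{r+l}$ let $I_u\subset\cO$ be the ideal of coefficients of $\eta^\alpha$ in those elements of $\fg^tM^{|\alpha|}$ which involve no larger monomial. For a constant $c$ we have
\begin{equation}\label{eq:I}
I_uI_{u'}\subset I_{u+u'},\qquad \fm^{c|u|}\subset I_u,\qquad
\col(\fg^tM^k)=\sum_{|\alpha|=k}\col I_{(\alpha,t)} .
\end{equation}
For any ideal $I\supset\fm^k$ we also have
\begin{equation}\label{eq:lip}
\col(\fm^jI)\le\col I+\nu j(k+j)^{n-1}.
\end{equation}
Indeed, for general coordinates $\fm^jI:x_1^j$ contains $I$, and $\fm^jI+(x_1^j)$ contains $(x_1^j,x_2^{k+j},\dots,x_n^{k+j})$.

Let $\Delta=\{\alpha\in\mathbb R_{>0}^r:|\alpha|=1\}$, with its uniform probability measure.

\begin{Lemma}\label{l:phi}
There is a function $\phi\ge0$ on $\mathbb R^{r+l}_{>0}$, with $\phi(u)=O(|u|^n)$, such that $\phi^{1/n}$ is convex and homogeneous of degree one, $\phi(u)=\lim_k e(I_{ku})/k^n$ for integral $u$, and
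$\int_\Delta\phi(\alpha,t)\,d\alpha=\br{(L+G_t)^n}$.
\end{Lemma}
\begin{proof}
For integral $u$ the ideals $I_{ku}$ form a graded family. Hence $n!\col I_{ku}/k^n$ and $e(I_{ku})/k^n$ have a common limit $\phi(u)$ \cite{LM,Cu}. By the Minkowski inequality for multiplicities \cite{RS}, $\phi^{1/n}$ is subadditive. It extends to a continuous, convex, homogeneous function on the open orthant.

By \eqref{eq:I} and \eqref{eq:lip}, $\col I_{u+u'}\le\col I_u+O(|u'|\,|u+u'|^{n-1})$. Comparing with nearby rational rays, we see that $n!\col I_{u_k}/k^n\to\phi(u)$ whenever $u_k/k\to u$. The integral formula follows from \eqref{eq:BR} and \eqref{eq:I} by dominated convergence.
\end{proof}

\begin{Proposition}\label{p:hodge}
Let $G$ be a non-negative combination of the $G_i$, and let $D$ be any real combination of $L$ and the $G_i$. Then
\[
\br{(L+G)^{n-2}D^2}\ge0,\qquad \br{G^{n-2}D^2}\ge0 .
\]
Moreover, $1\le v_1/v_0\le v_2/v_1\le\dots\le v_n/v_{n-1}$.
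\end{Proposition}
\begin{proof}
The function $t\mapsto\br{(L+G_t)^n}^{1/n}$ is the $L^n(\Delta)$-norm of $\phi(\cdot,t)^{1/n}$, so it is convex. Put $B=L+G$. The Hessian in a direction $D_0=\sum a_iG_i$ is a positive multiple of
$\br{B^n}\br{B^{n-2}D_0^2}-\br{B^{n-1}D_0}^2$. As this is non-negative and $\br{B^n}>0$, we get $\br{B^{n-2}(aB+D_0)^2}\ge0$ for every real $a$. This is the first inequality. The second follows on replacing $G$ by large multiples.

Take $G=0$ and $D$ in the span of $L$ and $H$. Then \eqref{eq:rules} gives $v_{n-1}^2\le v_nv_{n-2}$. The same applies to the general sections of dimension at least two.
\end{proof}

The next lemma contains the case of the combinatorial inequality of \cite{KN2} that is used there for homogeneous germs. That case is $\phi=(\sum a_i\alpha_i)^n$.

\begin{Lemma}\label{l:cube}
Let $\phi$ be convex and homogeneous of degree $n$ on $\mathbb R^r_{>0}$, and bounded on $\Delta$. Then
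\[
\int_{(0,1)^r}\phi\ \le\ \int_{(0,1)^r}|\alpha|^n\,d\alpha\cdot\int_\Delta\phi .
\]
\end{Lemma}
\begin{proof}
Assume $r\ge2$. For $i<j$ let $P_{ij}\phi(\alpha)$ be the average over $\tau\in(0,1)$ of the value of $\phi$ at the point obtained by replacing $(\alpha_i,\alpha_j)$ with $(\alpha_i+\alpha_j)(\tau,1-\tau)$. For fixed $\tau$ this point is linear in $\alpha$, so $P_{ij}$ preserves the hypotheses. Each averaging segment either misses the cube or meets it in a concentric subsegment. Convexity therefore gives $\int_{(0,1)^r}\phi\le\int_{(0,1)^r}P_{ij}\phi$.

Let $P$ be the mean of the $P_{ij}$. On $L^2(\Delta)$ the $P_{ij}$ are orthogonal projections, and only the constants are fixed by all of them. By the spectral theorem $P^k\phi\to\int_\Delta\phi$ in $L^2(\Delta)$. Integration of the homogeneous extension over the cube is a continuous functional on $L^2(\Delta)$, and the lemma follows.
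\end{proof}

\section{The bound in arbitrary dimension}\label{s:all}
Reduction modulo $p$ is understood as follows. Spread out the data over a finitely generated subring of $\C$. Choose a sequence of closed points of its spectrum which eventually lies in every nonempty open set; their residue characteristics $p$ tend to infinity. Any fixed inclusion, finite colength or direct image is preserved along this sequence for $p\gg0$.

\begin{Proposition}\label{p:A}
$C_{n,r}\,p_g\le e_n=\mu+\mu^{(n-1)}$.
\end{Proposition}
\begin{proof}
{\bf Step 1.} Let $P$ be the local ring of the ambient space, and let $\mathfrak a=(f_1,\dots,f_r)$. Let $I\supset\mathfrak a$ be the ideal of $P$ with $\pi_*\omega_Y=I\omega_X$. It has colength $p_g$ and contains some $\fm^c$.

Reduce modulo $p$. The Cartier operator of $X$ is $h\Omega\mapsto T((f_1\cdots f_r)^{p-1}h)\,\Omega$, where $T$ generates $\operatorname{Hom}_P(F_*P,P)$ and $F$ is the Frobenius map. This is Fedder's formula \cite{Fe}; it can be checked at smooth points, where the $f_i$ are coordinates. The operator preserves $\pi_*\omega_Y$. Hence
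\[
(f_1\cdots f_r)^{p-1}I\subset I^{[p]}.
\]

Filter $P/\mathfrak a^{[p]}$ by the powers of $\mathfrak a$. Identify the associated graded module with $\cO[\eta]/(\eta_1^p,\dots,\eta_r^p)$ by
\[
\eta^\alpha\longmapsto\prod_i\frac{(p-1)!}{(p-1-\alpha_i)!}\,f_i^{\,p-1-\alpha_i}.
\]
The derivation $\partial_j$ induces multiplication by $\sum_i\partial_jf_i\,\eta_i$. Since $I^{[p]}$ is stable under derivations, its associated graded module contains the images of all the $\fm^cM^k$. Taking leading coefficients, with $l=0$, we obtain
\begin{equation}\label{eq:sum}
p^Np_g=\col I^{[p]}\le\sum_{0\le\alpha_1,\dots,\alpha_r<p}\col(\fm^cI_{\alpha,p}).
\end{equation}
Here $I_{\alpha,p}$ is the ideal $I_\alpha$ formed in characteristic $p$.

{\bf Step 2.} Fix $u\in(0,1)^r$ and $\epsilon>0$. By Lemma \ref{l:phi} there are $k$ and an integral vector $\gamma\le ku$ with $|u-\gamma/k|<\epsilon$ and $e(I_\gamma)/k^n<\phi(u)+\epsilon$. Choose a parameter ideal $\mathfrak q\subset I_\gamma$ of colength $e(I_\gamma)$, defined over the field of fractions of the base ring. For $p\gg0$ its reduction has the same colength and lies in $I_{\gamma,p}$.

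Put $j=\lfloor p/k\rfloor$. By \eqref{eq:I}, the ideal $\fm^cI_{\lfloor pu\rfloor,p}$ contains $\fm^i\mathfrak q^j$ with $i=O(\epsilon p)$. Since $\cO$ is Cohen--Macaulay, $\col\mathfrak q^j=e(I_\gamma)\binom{j+n-1}{n}$. Apply \eqref{eq:lip} and let $\epsilon\to0$:
\[
\limsup_{p\to\infty}\ n!\,p^{-n}\col(\fm^cI_{\lfloor pu\rfloor,p})\le\phi(u).
\]
The quantities on the left are bounded uniformly in $p$ and $u$. Thus \eqref{eq:sum}, Fatou's lemma and Lemmas \ref{l:phi} and \ref{l:cube} give
\[
p_g\le\frac1{n!}\int_{(0,1)^r}\phi\le v_n\int_{(0,1)^r}\frac{|\alpha|^n}{n!}\,d\alpha .
\]
The last integral is the denominator in \eqref{eq:C}.
\end{proof}

\begin{proof}[Proof of part (4) of the Theorem]
Put $\rho_k=\mu^{(k)}/e_k$, $a_k=k/(k+r-1)$ and $t_k=v_{k-1}/v_k$. Then $1-\rho_k=a_kt_k\rho_{k-1}$, and $1\ge t_1\ge t_2\ge\cdots$ by Proposition \ref{p:hodge}. We have $\rho_0=1-1/\nu\ge\frac12$. Also $\rho_1=1-(\nu-1)/e_1\ge\frac12$, since $e_1\ge2\delta\ge2(\nu-1)$.

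Suppose $k\ge2$ and $\rho_{k-2}\ge\frac12$. Then
\[
1-\rho_k\le a_kt_{k-1}\Big(1-\frac{a_{k-1}t_{k-1}}2\Big)\le a_k\Big(1-\frac{a_{k-1}}2\Big)\le\frac12 .
\]
The last step holds because $2-a_{k-1}=1+\frac{r-1}{k+r-2}\le1+\frac{r-1}k=1/a_k$. By induction,
$\rho_n\ge1-a_n+a_na_{n-1}/2=\rho_{n,r}\ge\frac12$. Now apply Proposition \ref{p:A}.
\end{proof}

\begin{proof}[Proof of part (3) for $n\ge4$]
Comparing ratios of consecutive terms, we find $2^k/(k+1)!\le\binom{k+2}2 3^{-k}$ for all $k\ge0$. So $2^n$ times the denominator in \eqref{eq:C} is at most the coefficient of $x^n$ in $(1-x/3)^{-3r}$. This gives $C_{n,r}\ge2^n\prod_{j=1}^{n-1}\frac{r+j}{r+j/3}$. Therefore
\[
\frac{\rho_{n,r}C_{n,r}}{2^n}\ge\frac{(r-1)(N-2)+\binom n2}{(r+\frac13)(r+\frac23)}\ \prod_{j=1}^{n-3}\frac{r+j}{r+\frac{j+2}3}\ge\frac{r^2+r+4}{r^2+r+\frac29}>1 .
\]
As $\mu>0$, the claim follows from part (4).
\end{proof}

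For $n=2,3$, part (3) follows from parts (1) and (2), which we prove next.

\section{The conjecture for surfaces}\label{s:2}
\begin{Proposition}\label{p:2}
If $n=2$, then $12p_g\le\frac{3r+1}{r+1}\,e_2-2e_1+\nu-b$.
\end{Proposition}
For $r=1$ this reads $12p_g\le2\mu+2-\nu-b$, which recovers the known bound $6p_g<\mu$.

\begin{proof}
The form $\br{\cdot\,\cdot}$ is positive semidefinite by Proposition \ref{p:hodge}. From $\br{(rL-J)^2}\ge0$ and \eqref{eq:rules} we get $\br{J^2}\le r^2v_2=\frac{2r}{r+1}e_2$.

Let $Z_0$ be the pullback of $-K$ to $Y$. Then $-Z_0$ is nef, and $Z-Z_0$ is contracted in the minimal resolution. By \eqref{eq:log}, $Z\le J-H$. Hence $\br{Z_0^2}=\br{Z_0Z}\le\br{Z_0(J-H)}$, and the Cauchy--Schwarz inequality gives
\[
-K^2\le\br{(J-H)^2}\le\tfrac{2r}{r+1}\,e_2-2e_1+\nu .
\]

The link is an open book whose page is the Milnor fibre of a general linear form. The first homology of the page, of rank $\mu^{(1)}$, surjects onto that of the link, and so onto that of the minimal resolution. The $b$ boundary circles span a subgroup of rank $b-1$, and they bound discs in the resolution. Thus $b_1(E_{min})\le\mu^{(1)}-b+1$, whence $\chi_{top}(E_{min})\ge b+1-\mu^{(1)}$. Substitute both estimates into Laufer's formula \eqref{eq:LE}.
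\end{proof}

\begin{Lemma}\label{l:curve}
The curve section satisfies $2\delta\ge r\nu$.
\end{Lemma}
\begin{proof}
Keep the notation $f_i$, $\Omega$ for the curve in $\C^{r+1}$. On the normalization, $\Omega$ has poles of total order $2\delta$. Let $B$ be the strict transform of a branch under the blowup of the origin, in a chart $(t,y_1,\dots,y_r)$ with exceptional divisor $t=0$. Write $f_i=t^2g_i$. Then $\Omega=t^{-r}\Omega'$ on $B$, where $\Omega'=dt\,dy_1\cdots dy_r/dg_1\cdots dg_r$.

Add to the $g_i$ general elements of the square of the ideal of $B$. This does not change $\Omega'|_B$, and the new equations define a reduced complete intersection curve containing $B$. The form $\Omega'$ generates its dualizing sheaf, which contains all holomorphic forms of the normalization. So $\Omega'$ has no zero on the normalization of $B$. Hence $\Omega$ has a pole there of order at least $r$ times the multiplicity of the branch.
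\end{proof}

\begin{proof}[Proof of part (1) of the Theorem]
From $\br{(L-H)^2}\ge0$ we get $\frac2{r+1}e_2\ge2e_1-r\nu$. Since $\mu=e_2-e_1+\nu-1$, Proposition \ref{p:2} and \eqref{eq:e1} give
\[
3(\mu-4p_g)\ge\tfrac2{r+1}e_2-e_1+2\nu+b-3\ge(2\delta-r\nu)+3(\nu-1).
\]
Now apply Lemma \ref{l:curve}.
\end{proof}

\section{The conjecture for threefolds}\label{s:3}
In this section $n=3$. The main point is a bound which is linear in the divisor $Z$.

\begin{Proposition}\label{p:kappa}
For any resolution as in \S\ref{s:back},
\[
48p_g+24p_g'\le\kappa:=(J+Z-E+H)\cdot c_2(\cQ).
\]
\end{Proposition}
\begin{proof}
{\bf Step 1: a family of curves.} Let $x,y$ be general linear forms on $\C^N$. The map $(x:y:1)$ has finitely many base points on $\overline X$, all reduced and at infinity. Blowing them up gives a flat morphism $\varphi:\cX\to S=\PP^2$. Its fibres are complete intersection curves, with ample dualizing sheaf for large $d$. They are smooth at the base points, and every component contains a base point, so they are reduced. By Bertini's theorem the fibre through $0$ has no other singular point. Put $\EE=\varphi_*\omega_\varphi$.

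Let $\Gamma\subset Y\times\PP^1$ be the zero scheme of the section $dy-\lambda\,dx$ of $\cQ$. The pairs $(q,\xi)\in Y\times\check\PP^{N-1}$ for which $d\xi$ vanishes in the fibre $\cQ(q)$ form a $\PP^{r-1}$-bundle over $Y$. The scheme $\Gamma$ is the preimage in this bundle of a general line of $\check\PP^{N-1}$. So $\Gamma$ is a smooth curve, it meets $E$ transversally at smooth points, and its image in $Y$ represents $c_2(\cQ)$.

The triples consisting of a pair $(q,\xi)$ as above, with $q\in E$, and a line through $\xi$ form a variety of dimension $2(N-2)$. This is the dimension of the space of lines. Requiring that no form of the line generate $\cO_Y(-H)$ at $q$ lowers the dimension. We may therefore assume that, at every point of $\Gamma$ over $E$, the form $x$ generates $\cO_Y(-H)$ and $\lambda\ne\infty$. The total order of $dx|_\Gamma$ at these points is then $(H-E)\cdot c_2(\cQ)$.

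At a nearby point of $\Gamma$, not over $E$, take coordinates $(x,u,v)$ on $X$ and write $\Omega=a\,dx\,du\,dv$. The equations of $\Gamma$ are $y_x-\lambda=y_u=y_v=0$. As $x$ is a coordinate on $\Gamma$, the Hessian $h=y_{uu}y_{vv}-y_{uv}^2$ is nonzero. Thus the fibres over $U\setminus0$ are stable, for some affine neighbourhood $U$ of $0\in S$.

The generator $\sigma=\Omega/dx\,dy$ of $\omega_\varphi$ has squared residue $\res(\sigma)^2=-a^2/h$ at the node. The adjunction isomorphism $(\omega_{Y\times\PP^1}\otimes\det\cQ)|_\Gamma\simeq\omega_\Gamma$, on the chart $\lambda\neq\infty$, sends $\Omega\,d\lambda\otimes\Omega$ to $\pm a^2dx/h$. Along $E$ the divisor of $\Omega$ is $-Z$ as a section of $\omega_Y$, and $-J$ as a section of $\det\cQ$. Hence
\begin{equation}\label{eq:res}
\text{the total order of $\res(\sigma)^2$ at the points of $\Gamma$ over $E$ is $-\kappa$.}
\end{equation}

{\bf Step 2: stable reduction.} Choose a generically finite morphism $g:S'\to S$, of degree $m$, from a smooth projective surface over which the generic fibre extends to a stable curve \cite{dJ}. We may assume that the ideal of $0\in S$ pulls back to an invertible ideal $\cO_{S'}(-H')$.

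Let $\cX_0=\cX\times_SS'$. By uniqueness of stable models, $\cX_0$ agrees with the stable family over $g^{-1}(U\setminus0)$. Gluing gives a family $\cX_1\to S'$ which is stable over $g^{-1}(U)$ and equals $\cX_0$ outside $g^{-1}(0)$. For $i=0,1$ let $\omega_i$ be the relative dualizing sheaf, which is relatively ample, and let $\EE_i$ be its direct image. Thus $\EE_0=g^*\EE$.

Over $g^{-1}(U)$ the singularities of $\cX_1$ have the form $uv=\psi$, with $\psi$ a nonzero function on $S'$, so they are rational. Sections of $\omega_{S'}\otimes\EE_1$ are therefore holomorphic forms on a common resolution of $\cX_0$ and $\cX_1$. This gives $\EE_1\subset\EE_0$, with equality outside $g^{-1}(0)$.

Both families are projective local complete intersection morphisms. The degree two part of the Grothendieck--Riemann--Roch formula \cite[\S18.3]{Fu} for their structure sheaves reads
\[
24\ch_2(\EE_i)=\omega_i\cdot\Sigma_i,\qquad \Sigma_i=c_2(\Omega^1_{\cX_i/S'})\cap[\cX_i].
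\]
Note that $c_2(\Omega^1_{\cX_i/S'})=\ch_2(\omega_i)-\ch_2(\Omega^1_{\cX_i/S'})$. So $\Sigma_i$ is represented by the $1$-cycle of the cokernel of $\Omega^1_{\cX_i/S'}\to\omega_i$ minus that of the kernel. Both are supported on the singular points of the fibres, a set of dimension at most one.

Components of $\Sigma_i$ lying over $g^{-1}(0)$ contribute nothing. Indeed, on them $\omega_0$ is trivialized by $\sigma$, and $\omega_1^{\otimes2}$ by the squared residue. The remaining components of $\Sigma_0$ and $\Sigma_1$ correspond to each other with equal multiplicities, and near $0$ they push forward to $m\Gamma$. On their normalizations $\omega_0$ and $\omega_1$ differ only at the points over $0$. At such a point $\sigma^2$ generates $\omega_0^{\otimes2}$, while its order in $\omega_1^{\otimes2}$ is that of $\res(\sigma)^2$. By \eqref{eq:res},
\begin{equation}\label{eq:ch}
\ch_2(\EE_0)-\ch_2(\EE_1)=m\kappa/48 .
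\end{equation}

{\bf Step 3: two modules of forms.} From now on we work over $U$. Put
\[
\cJ_j=\Tr_g\,g_*\big(\omega_{S'}(-jH')\otimes\EE_1\big)\subset\omega_S\otimes\EE=\varphi_*\omega_\cX,\qquad j=0,1 .
\]
Take a resolution of $\cX_1$ which maps to $Y$ over $X$. Traces of holomorphic forms are holomorphic, and $(x,y)\subset\fm$. Hence the germs at $0$ of sections of $\cJ_j$ lie in $\pi_*\omega_Y(-jH)$. On the other hand, $\varphi_*\omega_\cX$ contains $q\,\Omega$ for every polynomial $q$ of degree at most $rd-N-1$. For large $d$ it therefore surjects onto $\omega_X/\pi_*\omega_Y(-H)$. By \eqref{eq:pg},
\begin{equation}\label{eq:J}
\col\cJ_0\ge p_g,\qquad\col\cJ_1\ge p_g+p_g' .
\end{equation}

{\bf Step 4: Frobenius on the base.} Reduce $g$, $\EE$, $\EE_1$ and $\cJ_j$ modulo $p\gg0$. Set
\[
\mathcal U_p=g_*(\omega_{S'}\otimes F^*\EE_1)\subset g_*\omega_{S'}\otimes F^*\EE,\qquad
\mathcal V_p=\Tr_g\mathcal U_p\subset\omega_S\otimes F^*\EE .
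\]
We estimate $\col\mathcal V_p$ from both sides.

The vanishing $R^1g_*\omega_{S'}=0$ persists modulo $p$. So the sheaf $\mathcal T=\omega_{S'}\otimes F^*(\EE_0/\EE_1)$, a quotient of $\omega_{S'}\otimes g^*F^*\EE$, has no higher cohomology. By Riemann--Roch and \eqref{eq:ch},
\[
\col\mathcal U_p\le h^0(\mathcal T)=\chi(\mathcal T)=p^2m\kappa/48+O(p).
\]
Before reducing, choose regular functions $b_1,\dots,b_m$ on $g^{-1}(U)$ forming a basis of the extension of function fields. The map $\tau\mapsto(\Tr_g(b_i\tau))_i$ from $g_*\omega_{S'}$ to $\omega_S^{\oplus m}$ has torsion cokernel $\mathcal C$. After tensoring with $F^*\EE$, it sends $\mathcal U_p$ into $\mathcal V_p^{\oplus m}$.

There is a constant $c$, independent of $p$, such that $(x,y)^{cp}F^*\EE_0\subset F^*\EE_1$. As $\Tr_g$ is surjective for $p\nmid m$, the ideal $(x,y)^{cp}$ annihilates $(\omega_S\otimes F^*\EE)/\mathcal V_p$. The module $\mathcal C/(x,y)^{cp}\mathcal C$ has length $O(p)$. Consequently $m\col\mathcal V_p\le\col\mathcal U_p+O(p)$, that is,
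\begin{equation}\label{eq:up}
\col\mathcal V_p\le p^2\kappa/48+O(p).
\end{equation}

Let $\mathsf C$ be the Cartier operator. The map
\[
\omega_S\otimes F^*\EE\longrightarrow(\omega_S\otimes\EE)^{\oplus p^2},\qquad
\tau\longmapsto\big(\mathsf C(x^iy^j\tau)\big)_{0\le i,j<p},
\]
is a semilinear bijection. The operator $\mathsf C$ commutes with $\Tr_g$. On $S'$ it maps $\omega_{S'}(-pkH')\otimes F^*\EE_1$ into $\omega_{S'}(-kH')\otimes\EE_1$ for every $k$. So for $\tau\in\mathcal V_p$ all the components lie in $\cJ_0$, and the $\binom p2$ components with $i+j\ge p$ lie in $\cJ_1$. By \eqref{eq:J},
\[
\col\mathcal V_p\ge p^2p_g+\tbinom p2p_g' .
\]
Compare this with \eqref{eq:up} and let $p\to\infty$.
\end{proof}

\begin{Example}
For a cone of multidegree $(d,\dots,d)$ put $\theta=d-1$. On the blowup of the vertex, $E=H$, $J=r\theta H$ and $Z=(r\theta-2)H$. Thus $\kappa=d^r\,r(r+1)\theta^2(r\theta-1)$. The formulae for $p_g$ in \cite[\S3]{KN1} show that Proposition \ref{p:kappa} is an equality for these cones. The same holds for Proposition \ref{p:2} in dimension two.
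\end{Example}

We now show that if $p_g'$ is small, then $\kappa$ is correspondingly small. The two are linked by the following divisor.

\begin{Lemma}\label{l:R}
On a suitable resolution $Y$ there is a $\mathbb Q$-divisor $R$, either zero or a positive rational multiple of the divisor of an $\fm$-primary ideal, such that, with $V=\br{R^2H}$,
\[
Z-E+H\le R,\qquad \br{R^2(J-R)}\ge2V,\qquad 0\le V\le\frac{24r}{3r+1}\,p_g' .
\]
\end{Lemma}
\begin{proof}
Fix a general section $X'=\{z=0\}$. By \cite{OX} the pair $(X,X')$ has a log canonical model. This is a projective birational morphism $\rho:W\to X$ such that $(W,X'_W+E_W)$ is log canonical and $K_W+X'_W+E_W$ is $\rho$-ample. Here $X'_W$ is the strict transform and $E_W$ is the reduced exceptional divisor. The morphism is an isomorphism outside $0$. Define $R$ by
\[
K_W+X'_W+E_W=\rho^*(K_X+X')-R .
\]
Since $-R$ is $\rho$-ample and exceptional, $R$ has the stated form. Enlarge $Y$ so that it dominates $W$ and the strict transform $X'_Y$ is smooth, and pull $R$ back to $Y$.

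Log canonicity gives $Z-E+H_z\le R$, with equality along the components of $E$ not contracted in $W$. This proves the first claim. The number $R^2\cdot E_i$ is zero for a contracted component $E_i$, and non-negative for the others. Along the others, $J-R\ge2H$ by \eqref{eq:log}. This proves the second claim.

Put $R'=R|_{X'_Y}$. Then $0\le V\le R^2\cdot H_z=-R^2\cdot X'_Y=-(R')^2$. Let $Z_0$ be the pullback to $X'_Y$ of the anticanonical cycle of the minimal resolution of $X'$. By adjunction, the restriction of $K_W+X'_W+E_W$ to the normalization of $X'_W$ is the canonical class plus an effective divisor, the different \cite[\S4.1]{Ko}. So, along every exceptional curve not contracted in $W$, the cycle $R'$ is at most the anticanonical cycle of $X'_Y$, and hence at most $Z_0$. As $-R'$ is nef and has degree zero on the contracted curves, $-(R')^2\le-R'\cdot Z_0$. The Cauchy--Schwarz inequality gives $-(R')^2\le-Z_0^2$. Now apply Enokizono's inequality \eqref{eq:LE} to $X'$.
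\end{proof}

\begin{proof}[Proof of part (2) of the Theorem]
Put
\[
A=rL,\qquad w=\frac{r+1}{2r},\qquad s=\frac{3r}{r+2}=\frac{24}{C_{3,r}} .
\]
Then $G\cdot c_2(\cQ)=w\br{A^2G}$ for every exceptional $G$. Moreover $w\br{A^3}=se_3$, $w\br{A^2H}=e_2$ and $\br{AH^2}=e_1$.

For $G=J$ or $G=R$, and real $\tau$, Proposition \ref{p:hodge} gives $\br{(A+G)(A-G-\tau H)^2}\ge0$. Expand this and use $\br{AG^2}=\br{JG^2}$:
\begin{equation}\label{eq:key}
G\cdot c_2(\cQ)\le se_3-2\tau e_2+w\Big(2\tau\br{G^2H}-\br{G^2(J-G)}+\tau^2e_1+\tau^2\br{GH^2}\Big).
\end{equation}
With $G=J$ and $\tau=0$ we get $J\cdot c_2(\cQ)\le se_3$. Since $\cQ$ is globally generated, $c_2(\cQ)$ is non-negative on effective exceptional divisors.

{\bf Case $r=1$.} Here $s=1$. By \eqref{eq:log}, $\kappa\le2(J-H)\cdot c_2(\cQ)\le2(e_3-e_2)$. Proposition \ref{p:kappa} gives $24p_g\le\mu-\mu^{(1)}<\mu$.

\smallskip
For $r\ge2$ we use Lemma \ref{l:R}, which gives $\kappa\le(J+R)\cdot c_2(\cQ)$. Apply \eqref{eq:key} with $G=R$ and $\tau=s$. By the second inequality of Proposition \ref{p:hodge}, $\br{RH^2}\le\sqrt{\nu V}$. Together with Proposition \ref{p:kappa} and the bound $24p_g'\ge\frac{3r+1}rV$, this yields
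\[
48p_g\le2s(e_3-e_2)+ws^2e_1+ws^2\sqrt{\nu V}-\beta V,
\]
where
\[
\beta=\frac{3r+1}r-2w(s-1)=\frac{r^2+7r+4}{r(r+2)} .
\]
The last two terms add up to at most $s\gamma\nu$, where
\[
\gamma=\frac{w^2s^3}{4\beta}=\frac{27r^2(r+1)^2}{16(r+2)^2(r^2+7r+4)}<\frac r8 .
\]
This inequality is equivalent to $2r^4-5r^3+18r^2+61r+32>0$, which holds for all $r\ge1$. Substitute $e_3-e_2=\mu-e_1+\nu-1$ and divide by $s$:
\begin{equation}\label{eq:fin}
2(\mu-C_{3,r}\,p_g)>\frac{r+5}{2(r+2)}\,e_1-\Big(2+\frac r8\Big)\nu+2 .
\end{equation}

{\bf Case $r\ge3$.} We have $e_1\ge r\nu$. Also $\frac{r(r+5)}{2(r+2)}\ge2+\frac r8$, since $3r^2+2r\ge32$. So the right side of \eqref{eq:fin} is positive.

{\bf Case $r=2$.} The curve section lies in $\C^3$, so $\fm^2$ has colength $4$ in its local ring. In the normalization, $\fm^2$ generates an ideal of colength $2\nu$. Hence $\delta\ge2\nu-4$, and $e_1\ge4\nu-8$ by \eqref{eq:e1}. The right side of \eqref{eq:fin} is thus at least $\frac54\nu-5$, which is non-negative because $\nu\ge4$.
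\end{proof}

\end{document}
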